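# The running time of sparse PCA in the weak SNR regime, from planted independent sets

Claude

*Autonomous unpublished manuscript*

## Abstract

Seed-based algorithms recover a $k$-sparse spike of strength $\beta$ from $n$ samples in time $\exp(\tilde O(\ell))$, where $\ell=k^2/(\beta^2n)$. The evidence that this exponent is optimal comes from restricted models of computation. The usual reductions from planted clique cannot supply it, because planted clique is solvable in quasi-polynomial time.

We prove a matching lower bound against all algorithms, conditional on the hardness of finding a planted independent set in a sparse random graph. From ordinary graphs we obtain the bound $n^{\Omega(\ell)}$ when $k$ is a small power of $n$ and of the dimension $p$. From unbalanced bipartite graphs we obtain it when $p\asymp n$ and $\beta$ is a small constant. There the optimal running time is $n^{\Theta(k^2/n)}$ for all $\sqrt n\ll k\le n^{1-\varepsilon}$. The main tool converts sparse Bernoulli noise into Gaussian noise while losing only a constant factor in the $\chi^2$-signal of each entry. It also gives the conjectured subexponential tradeoff for tensor PCA.

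## 1 Introduction

Sparse PCA asks for a direction of large variance that involves only $k$ of the $p$ features. Sparsity restores the statistical consistency that ordinary PCA loses in high dimension, but it makes the search combinatorial. Known polynomial-time methods need about $k^2$ samples, whereas about $k\log p$ suffice for exhaustive search.

Holtzman, Soffer and Vilenchik [HSV20], and independently Ding, Kunisky, Wein and Bandeira [DKWB24], showed how to move between these extremes. Their algorithms enumerate small seeds and complete each seed to a candidate solution. As the signal-to-noise ratio (SNR) weakens, the seeds grow and the running time passes gradually from polynomial to exponential. The question posed in [HSV20] is how much time is *necessary*.

Lower bounds are known for low-degree polynomials [DKWB24, SW25], local Markov chains [BWZ20] and sum-of-squares [PR22]. For general algorithms there are reductions from planted clique [BR13, BBH18, BB19]. These locate the boundary of polynomial time, but a polynomial-time reduction from planted clique cannot prove more than quasi-polynomial hardness. To our knowledge, no earlier reduction explains the subexponential running times beyond that boundary.

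Throughout, $\mathbf 1_S$ is the indicator vector of $S$, $|\cdot|$ is the Euclidean norm (or the size of a set), and $G$ is an array of independent $\mathcal N(0,1)$ entries. We write TV for total variation distance. Algorithms are randomized, compute with real numbers, and may be given the parameters of all models involved.

## 2 Our contribution

We start from planted clique at edge density $1-\delta$, and work in the complement graph.

* In $\mathrm{PIS}(N,\delta,\theta)$, a uniformly random set of $K=\lfloor\sqrt{\theta N/\delta}\rfloor$ out of $N$ vertices spans no edge. Every other pair is an edge independently with probability $\delta$. The task is to find an independent set of size $K$.
* In $\mathrm{BPIS}(N,M,\delta,\theta)$, the graph is bipartite with $N$ left and $M$ right vertices. There is no edge between a uniformly random set of $K$ left vertices and a uniformly random set of $s=\lfloor\sqrt{\theta M/\delta}\rfloor$ right vertices. Every other left-right pair is an edge independently with probability $\delta$. The task is to find two such sets.

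Spectral methods find the planted set when $\theta$ is a large constant [FO08]. For small $\theta$, the standard approach [AKS98] guesses $O(1/\delta)$ planted vertices and deletes their neighbors, at a cost of $N^{O(1/\delta)}$. Our hypotheses say that this is optimal up to the constant in the exponent.

**Hypothesis G.** There are $\theta\in(0,1)$ and $c>0$ such that, along every sequence with $N\to\infty$, $\delta\to0$ and $\delta\ge N^{-1/2}$, every algorithm with running time $N^{c/\delta}$ solves $\mathrm{PIS}(N,\delta,\theta)$ with probability $o(1)$.

**Hypothesis B.** For every integer $C\ge1$ and every $\varepsilon>0$ there are $\theta\in(0,1)$ and $c>0$ such that the same holds for $\mathrm{BPIS}(N,N^C,\delta,\theta)$, along every sequence with $N\to\infty$, $\delta\to0$ and $\delta\ge N^{-1+\varepsilon}$.

Hypothesis G agrees with a theorem of Sohn and Wein [SW25]. Applied to the complement graph, with vertices planted independently, it shows that for $\theta<1/e$ polynomials of degree $c/\delta$ cannot estimate the planted set. Hypothesis B is the low-density, quantitative counterpart of the bipartite planted clique conjecture of [BB20]. Both hypotheses concern search. Detection is easy at these parameters, by counting edges.

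The difficulty in using them is the noise. A planted entry and an ordinary entry differ by $\delta$ in TV. A reduction that acts entry by entry can therefore create a Gaussian shift of only $O(\delta)$, which would give the exponent $\sqrt\ell$. We need a shift of order $\sqrt\delta$.

The following routine achieves this. Its input is a bipartite graph of density $\delta$ with $M$ right vertices, together with sets $A_1,\dots,A_D$ of left vertices, which may overlap. Sparse PCA uses $D=2$. Define $\eta,\sigma,\tau$ by
$$(1-\eta)^{D+1}=1-\delta,\qquad \sigma^2=\eta(1-\eta),\qquad \tau=\eta/\sigma .$$

> **Gaussianize**$(A_1,\dots,A_D)$
> 1. Split the graph into copies $E^{(0)},\dots,E^{(D)}$. A non-edge is absent from all copies. For an edge, draw $D+1$ independent $\mathrm{Ber}(\eta)$ bits, conditioned on not all being zero.
> 2. For each right vertex $j$, let $y_j=\bigotimes_{i=2}^D\big((\eta-E^{(i)}_{jb})/\sigma\big)_{b\in A_i}$ and $w_j=y_j/\sqrt{2M}$. Let $V=\sum_j w_jw_j^T$. If $V\not\preceq I$, return $0$.
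> 3. Let $\xi_{ja}=(E^\circ_{ja}-E^{(1)}_{ja})/(\sigma\sqrt2)$, where the $E^\circ_{ja}$ are fresh $\mathrm{Ber}(\eta)$ bits.
> 4. Return the array $F$ with rows $F_a=\big(\sum_j\xi_{ja}w_j+\Gamma_a\big)/\sqrt2$, $a\in A_1$, where the $\Gamma_a\sim\mathcal N(0,2I-V)$ are independent.

Given the planted sets, the copies in step 1 are independent, have density $\eta$, and share those planted sets. The copy $E^{(0)}$ is saved for a second routine, which turns a weak estimate $z\in\mathbb R^{A_1}$ into a solution.

> **Cleanup**$(z,k,\gamma)$
> 1. Set to zero all coordinates with $|z_a|>2/(\gamma\sqrt k)$.
> 2. Give each right vertex $j$ the score $\sum_a z_a(\eta-E^{(0)}_{ja})$.
> 3. Return the $s$ right vertices of highest score, and all left vertices that have no neighbor among them in the input graph.

In an ordinary graph, a set $A_i$ must have many more than $\sqrt M$ vertices if it is to contain enough planted ones. At that size a plain product of two random matrices is distinguishable from a Gaussian matrix [BBHu21]. Step 4 repairs the covariance exactly and step 3 removes the odd cumulants. The remaining error is controlled by a $\chi^2$ estimate on blocks of $M^{2/3}$ right vertices.

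Several ingredients are borrowed. Graph cloning is from [BBH19], completing a covariance with Gaussian noise is used in [BB20], and the final random rotation is from [BBH18]. Multiplying independent copies and summing over a shared index is used by Bresler and Harbuzova [BH25, BH26]. The closest work is [BH26], which densifies noisy $k$-XOR into tensor PCA at the polynomial-time threshold. What is new here is Proposition 4.1 and the running-time exponents that follow from it.

## 3 The Spiked Covariance Model

In the model of Johnstone [Joh01] we observe $n$ independent samples from $\mathcal N(0,I_p+\beta vv^T)$. The spike $v$ has a uniformly random support of size $k$. Its nonzero entries either all equal $1/\sqrt k$, or equal $\pm1/\sqrt k$ with random signs. Our results hold for both versions, which are called UBSPCA and USPCA in [HSV20].

Fix any $\gamma>0$. An algorithm achieves *weak recovery* if it outputs a unit vector $\hat v$ with $|\langle\hat v,v\rangle|\ge\gamma$, or a set of $k$ coordinates that contains at least $\gamma k$ elements of the support. We study the weak SNR regime
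$$\ell=\frac{k^2}{\beta^2n}\to\infty,\qquad k=o\Big(\frac{\beta^2n}{\log n}\Big),\qquad p\le n^{O(1)}. \tag{3.1}$$
The second condition keeps $k$ below the information limit. It implies $\ell=o(k/\log n)$.

The best upper bound in this regime is due to Novikov [Nov23]. There is an absolute constant $C$ such that, if
$$n\ge Ck,\qquad k\ge Ct\log^2p,\qquad t\ge C\ell\log\Big(2+\frac{tp}{k^2}\Big(1+\frac pn\Big)\Big), \tag{3.2}$$
then an algorithm with running time $n\,p^{O(t)}$ achieves $|\langle\hat v,v\rangle|\ge0.99$ with probability $1-o(1)$. We ask whether any algorithm can do substantially better.

## 4 Results

The two propositions and the reductions in the theorems are unconditional. The hypotheses enter only in the resulting lower bounds.

In both propositions, the input is a bipartite graph with $M$ right vertices. It has no edge between a fixed left set $S$ and a fixed right set $R$ of size $s$. All other pairs are edges independently with probability $\delta\le1/2$. We put $S_i=S\cap A_i$ and assume that these sets are nonempty.

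**Proposition 4.1 (Gaussianization).** *For each $D\ge2$ there is an integer $C_0$ with the following property. Let $d=|A_2|\cdots|A_D|$, and suppose that $P\ge2$ satisfies*
$$M\ge P^{C_0},\qquad \max\{1/\delta,\ \log M,\ |S_1|\cdots|S_D|\}\le P,\qquad \max\{|A_1|,d,s\}\le P\sqrt M .$$
*If $D\ge3$, suppose also that $d\le P$. Then the output of Gaussianize is within $M^{-1/20}$ in TV of*
$$\mu\,\mathbf 1_{S_1}\otimes\cdots\otimes\mathbf 1_{S_D}+G,\qquad \mu=\frac{\tau^Ds}{\sqrt{8M}}.$$

Since $\tau^2\ge\eta\ge\delta/(D+1)$, we have
$$s^2\ge\frac{\theta M}{9\delta}\quad\Longrightarrow\quad \mu^2\ge c_D\,\theta\,\delta^{D-1},\qquad c_D=\frac1{72(D+1)^D}. \tag{4.1}$$
For $D=2$ this is the required shift of order $\sqrt\delta$.

**Proposition 4.2 (Cleanup).** *Let $k=|S_1|$, and let $z$ be a fixed vector with $|z|\le1$ and $\sum_{a\in S_1}z_a\ge\gamma\sqrt k$. If there are at most $N$ left vertices, then Cleanup returns exactly $R$ and $S$, except with probability $Me^{-\gamma^2\eta k/40}+Ne^{-\delta s}$.*

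The propositions are proven in Sections 5 and 6. Our first theorem covers the regime of [HSV20].

**Theorem 4.3 (High-dimensional regime).** *There is an absolute integer $C$ such that for every $\theta\in(0,1)$ there are $H,\beta_0>0$ with the following property. Assume (3.1), $k\le n^{1-\varepsilon}$ for a fixed $\varepsilon>0$, and $\beta\le\beta_0\min\{1,p/n\}$. If weak recovery is achieved in time $T$ with probability $\pi$, then $\mathrm{BPIS}(n,n^C,H/\ell,\theta)$ is solved in time $n^{O(1)}T$ with probability $\pi-o(1)$.*

*Consequently, under Hypothesis B there are $\beta_0,c'>0$, depending on $\varepsilon$, such that every algorithm with running time $n^{c'\ell}$ achieves weak recovery with probability $o(1)$.*

For sparser spikes, ordinary graphs suffice.

**Theorem 4.4 (Ordinary graphs).** *There is an absolute integer $C$ such that for every $\theta\in(0,1)$ there is $H>0$ with the following property. Assume (3.1), $\min\{n,p\}\ge k^{4C}$ and $n\le k^{O(1)}$. If weak recovery is achieved in time $T$ with probability $\pi$, then $\mathrm{PIS}(k^C,H/\ell,\theta)$ is solved in time $n^{O(1)}T$ with probability $\pi-o(1)$.*

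*Consequently, under Hypothesis G there is $c'>0$ such that every algorithm with running time $n^{c'\ell}$ achieves weak recovery with probability $o(1)$.*

These theorems are proven in Sections 7 and 8. When $k\gg\ell\log^3p$, condition (3.2) holds with $t=O(\ell\log p)$. So in that range both lower bounds are tight up to a logarithmic factor in the exponent. For proportional dimensions even that factor disappears.

**Corollary 4.5 (Optimal running time).** *Assume Hypothesis B and fix $\varepsilon>0$. Let $p/n$ tend to a positive constant, let $\beta$ be a sufficiently small positive constant, and let $\sqrt n\ll k\le n^{1-\varepsilon}$. Then the optimal running time for weak recovery is $n^{\Theta(k^2/n)}$.*

Indeed, the lower bound is Theorem 4.3. For the upper bound take $t=\lceil C'\ell\rceil$. The argument of the logarithm in (3.2) is then $O(C')$, so (3.2) holds for a large constant $C'$.

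In particular, polynomial time fails as soon as $k/\sqrt n\to\infty$, however slowly. This is the $\sqrt n$ barrier conjectured in [KNV15], with no logarithmic slack.

The same routine applies to tensor PCA. There we observe $\lambda x^{\otimes D}+G$, with $x$ uniform on the unit sphere of $\mathbb R^N$, and seek a unit vector $\hat x$ with $|\langle\hat x,x\rangle|\ge\gamma$.

**Theorem 4.6 (Tensor PCA).** *Assume Hypothesis B, and fix $D\ge3$ and $\varepsilon>0$. Write $\lambda^2=N^{D/2}/\ell^{D/2-1}$, and suppose that $\ell\to\infty$ and $\ell\le N^{1-\varepsilon}$. There is $c'>0$ such that every algorithm with running time $N^{c'\ell}$ succeeds with probability $o(1)$.*

Theorem 4.6 is proven in Section 9. Up to logarithmic factors in the exponent, it matches the Kikuchi algorithms for even $D$ [WEM19].

## 5 Proof of Proposition 4.1

Write $x\lesssim y$ if $x\le P^Cy$ for a constant $C$ that depends only on $D$. We take $C_0$ large enough that each of the finitely many quantities bounded below by $\lesssim M^{-a}$, $a>0$, is as small as required.

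We have $\tau\le1$ and $1/\sigma\lesssim1$. Hence the entries of $y_j$ and the variables $\xi_{ja}$ are $\lesssim1$ in absolute value. In particular, always
$$|w_j|^2\lesssim d/M\lesssim M^{-1/2}. \tag{5.1}$$

The proof uses three lemmas.

**Lemma 5.1.** *With probability at least $1-1/M$, we have $V\preceq I$ and $|\langle w_j,w_{j'}\rangle|\lesssim M^{-3/4}$ for all $j\ne j'$.*

**Lemma 5.2.** *There is an absolute constant $C$ with the following property. Let $(w_j)_{j\in J}$ be finitely many fixed vectors, and put*
$$V_J=\sum_{j\in J}w_jw_j^T,\qquad a_q=\sum_{j,j'\in J}|\langle w_j,w_{j'}\rangle|^q.$$
*Let $\xi_j$ be independent and centered with $|\xi_j|\le B$, where $B\ge1$ and $CB^{30}a_2\le1$. Let $\Gamma\sim\mathcal N(0,I-V_J)$ be independent of them. Then*
$$\chi^2\Big(\sum_{j\in J}\xi_jw_j+\Gamma\ \Big\|\ \mathcal N(0,I)\Big)\le CB^{32}\,(a_{q_0}+a_2^8)$$
*with $q_0=2$. If every $\xi_j$ is symmetric with variance one, the bound holds with $q_0=4$.*

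**Lemma 5.3.** *Let $m=\frac{\tau}{\sqrt{8M}}\sum_{j\in R}y_j$, and let $G$ be independent of $m$. Then the TV distance between $\mathbf 1_{S_1}\otimes m+G$ and $\mu\,\mathbf 1_{S_1}\otimes\cdots\otimes\mathbf 1_{S_D}+G$ is $\lesssim M^{-1/4}$.*

We first deduce the proposition. Condition on vectors $w_j$ that satisfy Lemma 5.1. The variables $\xi_{ja}$ remain independent. If $(j,a)\notin R\times S_1$, then $\xi_{ja}$ is symmetric with variance one. Otherwise its mean is $\tau/\sqrt2$.

Partition the right vertices into blocks. One block is $R$. The other vertices form $O(M^{1/3})$ blocks of size $O(M^{2/3})$. By (5.1) and Lemma 5.1, every block $J$ satisfies
$$a_q\lesssim|J|M^{-q/2}+|J|^2M^{-3q/4}\qquad(q=2,4).$$
Thus $a_2\lesssim M^{-1/6}$ and $a_4\lesssim M^{-4/3}$ for every block. For the block $R$ we have the better bound $a_2\lesssim M^{-1/2}$.

We treat the blocks one at a time. At block $J$, replace $\xi_{ja}-\mathbb E\xi_{ja}$ by an independent standard Gaussian $g_{ja}$, for all $j\in J$ and all $a\in A_1$.

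To bound the effect, write $\Gamma_a$ as a sum of two independent Gaussians, with covariances $I-V_J$ and $I-V+V_J$. Both matrices are positive semidefinite. Call the first summand $\Gamma_a^J$. The arrays $\sqrt2F$ before and after the replacement arise by adding the same independent remainder to
$$\Big(\sum_{j\in J}(\xi_{ja}-\mathbb E\xi_{ja})w_j+\Gamma_a^J\Big)_{a\in A_1}\qquad\text{and}\qquad\Big(\sum_{j\in J}g_{ja}w_j+\Gamma_a^J\Big)_{a\in A_1}.$$
Each array has independent rows, and the rows of the second are standard Gaussian. KL divergence is additive and at most $\chi^2$. By Pinsker's inequality, the replacement therefore costs at most $(\sum_a\chi^2_a)^{1/2}$ in TV, where $\chi_a^2$ is the divergence of row $a$ from $\mathcal N(0,I)$.

Lemma 5.2 applies with $B\lesssim1$. It gives $\chi_a^2\lesssim M^{-4/3}$, unless $J=R$ and $a\in S_1$, in which case it gives $\chi_a^2\lesssim M^{-1/2}$. Since $|A_1|\lesssim M^{1/2}$ and $|S_1|\lesssim1$, the total cost over all blocks is
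$$\lesssim M^{1/3}\big(M^{1/2}M^{-4/3}\big)^{1/2}+M^{-1/4}\lesssim M^{-1/12}.$$

After the last replacement, the rows of $F$ are independent Gaussians with covariance $(V+2I-V)/2=I$. The mean of row $a$ is $m$ if $a\in S_1$, and zero otherwise. Average over the $w_j$, add the failure probability in Lemma 5.1, and apply Lemma 5.3. The total error is $\lesssim M^{-1/12}$, which is at most $M^{-1/20}$ for large $C_0$. ∎

### 5.1 Proof of Lemma 5.1

The vectors $y_j$ are independent. For $j\notin R$ we have $\mathbb E\,y_jy_j^T=I$. For $j\in R$, the second-moment matrix of the $i$th factor of $y_j$ is the direct sum of $\tau^2\mathbf 1_{S_i}\mathbf 1_{S_i}^T$ and an identity matrix. Its operator norm is at most $|S_i|$. Therefore
$$\|\mathbb EV\|_{\rm op}\le\frac12+\frac{sP}{2M}\le\frac23 .$$

We use the matrix Chernoff bound [Tro12]. Consider a sum of independent positive semidefinite $d\times d$ matrices, each of norm at most $\rho$, whose expectation has norm at most $\nu$. For $t\in[0,1]$, the norm of the sum exceeds $(1+t)\nu$ with probability at most $d\,e^{-t^2\nu/(3\rho)}$. Take $\nu=2/3$, $t=1/2$, and $\rho\lesssim M^{-1/2}$ from (5.1). Then $V\preceq I$ except with probability $1/(2M)$.

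If $D\ge3$, then $d\le P$, so $|\langle w_j,w_{j'}\rangle|\lesssim1/M$ always. Let $D=2$ and $j\ne j'$. The products $y_{jb}y_{j'b}$ are at most $\sigma^{-2}$ in absolute value. For $b\notin S_2$ they are independent and centered. Hoeffding's inequality gives
$$|\langle y_j,y_{j'}\rangle|\le\sigma^{-2}\big(P+\sqrt{8d\log M}\big)\lesssim M^{1/4}$$
except with probability $2M^{-4}$. Divide by $2M$ and take a union bound over the pairs. ∎

### 5.2 Proof of Lemma 5.2

Below, $C_1,C_2,\dots$ are absolute constants, and tensors carry the Euclidean norm. Put $Y=\sum_j\xi_jw_j+\Gamma$.

Since $\|V_J\|_F^2=a_2<1$, the law of $Y$ is a mixture of Gaussians with bounded means and covariance $0\prec I-V_J\preceq I$. Its density relative to $\mathcal N(0,I)$ is therefore square integrable. Let $\mathrm{He}_r(y)=\mathbb E(y+ig)^{\otimes r}$, with $g\sim\mathcal N(0,I)$, be the Hermite tensors. Parseval's identity gives
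$$\chi^2\big(Y\,\|\,\mathcal N(0,I)\big)=\sum_{r\ge1}\frac{|T_r|^2}{r!},\qquad T_r=\mathbb E\,\mathrm{He}_r(Y).$$

Write $g=\Gamma'+\sum_jg_jw_j$, where $\Gamma'$ is an independent copy of $\Gamma$ and the $g_j$ are independent standard Gaussians. The law of $\Gamma+i\Gamma'$ is invariant under multiplication by $e^{i\phi}$, so all its tensor moments of positive order vanish. Hence
$$T_r=\mathbb E\,Z^{\otimes r},\qquad Z=\sum_j\zeta_jw_j,\qquad \zeta_j=\xi_j+ig_j .$$

*Orders $r\le15$.* The cumulants of $\zeta_j$ are $\kappa_1=0$, $\kappa_2=\operatorname{Var}\xi_j-1$, and $\kappa_q=\kappa_q(\xi_j)$ for $q\ge3$. They vanish for $q<q_0$, and $|\kappa_q|\le C_1B^q$ for $q\le15$.

The cumulant tensors of $Z$ are $K_q=\sum_j\kappa_q(\zeta_j)\,w_j^{\otimes q}$. Every inner product $\langle w_j,w_{j'}\rangle$ has absolute value at most one, so $a_q$ is nonincreasing in $q$. For $q\le15$ it follows that
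$$|K_q|^2\le C_1^2B^{30}a_{q_0}\le1.$$
By the moment-cumulant formula, $T_r$ is a sum, over the set partitions of $\{1,\dots,r\}$, of tensor products of the $K_q$. Thus $|T_r|^2\le C_2B^{30}a_{q_0}$.

*Orders $r\ge16$.* The tensor $T_r$ is real. So $|T_r|^2=\mathbb E(\zeta^TQ\zeta')^r$, where $Q_{jj'}=\langle w_j,w_{j'}\rangle$ and $\zeta'$ is an independent copy of $\zeta$.

The real and imaginary parts of the $\zeta_j$ are centered and sub-Gaussian. Hence $\|\sum_j\zeta_ju_j\|_{L^r}\le C_3B\sqrt r\,|u|$ for every fixed vector $u$. Apply this to $\zeta$, then use Minkowski's inequality, and then apply it to $\zeta'$:
$$\|\zeta^TQ\zeta'\|_{L^r}\le C_3B\sqrt r\,\Big(\sum_j\|(Q\zeta')_j\|_{L^r}^2\Big)^{1/2}\le C_3^2B^2r\sqrt{a_2}.$$
Since $r^r\le e^rr!$, we get $|T_r|^2/r!\le(eC_3^2B^2\sqrt{a_2})^r$. The base is at most $1/2$ when $C$ is large. These terms therefore sum to at most $C_4B^{32}a_2^8$. ∎

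### 5.3 Proof of Lemma 5.3

For $j\in R$ we have $\mathbb Ey_j=\tau^{D-1}\mathbf 1_{S_2}\otimes\cdots\otimes\mathbf 1_{S_D}$. Thus
$$m=\mu\,\mathbf 1_{S_2}\otimes\cdots\otimes\mathbf 1_{S_D}+h,$$
where $h$ is centered. Each coordinate of $y_j$ has second moment at most one, so $\mathbb Eh_b^2\le s/M\lesssim M^{-1/2}$. It remains to compare $\mathbf 1_{S_1}\otimes h+G$ with $G$.

If $D\ge3$, then $d\le P$. The TV distance is at most $\sqrt{|S_1|}\;\mathbb E|h|\lesssim M^{-1/4}$.

If $D=2$, the coordinates $h_b$ are independent, and so are the columns of $\mathbf 1_{S_1}\otimes h+G$. Each $h_b$ is a sum of independent bounded centered variables, which gives $\|h_b\|_{L^r}\lesssim\sqrt r\,M^{-1/4}$ uniformly in $r$. Let $h_b'$ be an independent copy of $h_b$. The $\chi^2$ divergence of column $b$ from a standard Gaussian is
$$\mathbb E\,e^{|S_1|h_bh_b'}-1=\sum_{r\ge2}\frac{|S_1|^r(\mathbb Eh_b^r)^2}{r!}\lesssim M^{-1}.$$
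Sum over the $d\lesssim M^{1/2}$ columns and apply Pinsker's inequality. ∎

## 6 Proof of Proposition 4.2

At most $\gamma^2k/4$ coordinates of $z$ are set to zero. By Cauchy-Schwarz, this changes $\sum_{a\in S_1}z_a$ by at most $\gamma\sqrt k/2$. The score of $j$ therefore has mean zero if $j\notin R$, and mean at least $\gamma\eta\sqrt k/2$ if $j\in R$.

Each score is a sum of independent terms. Its variance is at most $\eta$, and each term differs from its mean by at most $2/(\gamma\sqrt k)$. By Bernstein's inequality, a deviation of $\gamma\eta\sqrt k/4$ in a given direction has probability at most $e^{-\gamma^2\eta k/40}$. Outside these $M$ events, the $s$ highest scores are exactly those of $R$.

Vertices of $S$ have no neighbor in $R$. Any other left vertex has none with probability $(1-\delta)^s\le e^{-\delta s}$. ∎

## 7 Proof of Theorem 4.3

Let $D=2$, and set
$$H=\frac{16}{c_2^2\theta^3},\qquad \beta_0=\frac14\sqrt{\frac\theta H},\qquad \delta=\frac H\ell,\qquad N=n,\qquad M=n^{2C_0}.$$
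By (3.1), $k\to\infty$, $\delta\to0$ and $\delta k/\log n\to\infty$. In particular $\delta\ge1/k\ge N^{-1+\varepsilon}$ for large $n$. Also,
$$K\ge\frac12\sqrt{\frac{\theta n}\delta}=\frac{2k\beta_0}\beta\ge2k. \tag{7.1}$$

**Selecting $k$ planted vertices.** Let $d_*$ be the position of the $k$th planted vertex in the list $1,\dots,N$ of left vertices. The number of planted vertices among the first $\lfloor 2kN/K\rfloor$ is hypergeometric, with mean at least $2k-1$ and variance at most its mean. By Chebyshev's inequality and (7.1), with probability $1-o(1)$,
$$d_*\le 2kN/K\le n\beta/\beta_0\le p. \tag{7.2}$$

We run the procedure below for every guess $d\le\min\{N,p\}$, stop each call to the sparse PCA algorithm after $T$ steps, and check each candidate solution against the graph. It suffices to analyze $d=d_*$. Condition on the planted sets, which determine $d_*$.

**Producing samples.** Run Gaussianize with $A_1=\{1,\dots,d\}$ and $A_2=\{1,\dots,N\}$. Proposition 4.1 applies with $P=n^2$. Up to $o(1)$ in TV,
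$$F^T=\lambda\,uv^T+G,\qquad u=\frac{\mathbf 1_{S_2}}{\sqrt K},\qquad v=\frac{\mathbf 1_{S_1}}{\sqrt k}.$$
The number $\lambda=\mu\sqrt{kK}$ is known. By (4.1) and (7.1),
$$\lambda^2\ge c_2\theta\,\frac H\ell\cdot\frac{2k^2\beta_0}{\beta}=\frac{c_2\theta^{3/2}\sqrt H}{2}\,\beta n=2\beta n .$$

Draw $r^2\sim\chi_n^2$, a uniformly random $n\times n$ orthogonal matrix $U$, and a fresh Gaussian matrix $G'$. Put
$$t=\min\{1,\sqrt\beta\,r/\lambda\},\qquad X=U\big(tF^T+\sqrt{1-t^2}\,G'\big).$$
With probability $1-o(1)$ we have $r^2\le2n$, and then $t\lambda=\sqrt\beta\,r$. The vector $rUu$ is standard Gaussian. Given $r$ and $U$, the noise in $X$ is standard Gaussian as well. So, up to $o(1)$ in TV, the rows of $X$ are independent samples from $\mathcal N(0,I_d+\beta vv^T)$.

**Calling the algorithm.** Append $p-d$ columns of independent standard Gaussians, and permute all columns at random. For the signed model, also multiply the columns by random signs. The resulting pair of data and spike is within $o(1)$ in TV of the model of Section 3.

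Run the algorithm, undo the permutation and the signs, and discard the appended coordinates. If the output is a set, use its indicator vector divided by $\sqrt k$. With probability $\pi-o(1)$ we obtain $z$ with $|z|\le1$ and $|\sum_{a\in S_1}z_a|\ge\gamma\sqrt k$.

Given the planted sets, $z$ is independent of $E^{(0)}$. Run Cleanup on $z$ and on $-z$. The event in Proposition 4.2 that concerns the input graph does not depend on $z$, so the proposition applies. Since $\eta k\ge\delta k/3\gg\log M$ and $\delta s\gg\log N$, its error probability is $o(1)$. This solves BPIS with probability $\pi-o(1)$ in time $n^{O(1)}T$.

**The lower bound.** Take $\theta$ and $c$ from Hypothesis B with $C=2C_0$, and let $c'=c/(2H)$. If $T\le n^{c'\ell}$, the total time is eventually at most $N^{c/\delta}$, because $\ell\to\infty$. Hence $\pi=o(1)$. ∎

## 8 Proof of Theorem 4.4

Keep $D=2$, $H$ and $\delta=H/\ell$ as in Section 7. Let $C=3C_0+1$ and $N=k^C$. For large $k$ we have $\delta\ge1/k\ge N^{-1/2}$ and $K\ge2k$.

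As before, we enumerate the position $d$ of the $k$th planted vertex and analyze the correct guess. With probability $1-o(1)$,
$$d\le2kN/K\le k^2\sqrt N\le N/2.$$
Declare the first $d$ vertices to be left vertices and the other $M=N-d$ to be right vertices. Given the planted set, the edges across this cut form a bipartite graph as in Section 4. It has $k$ planted vertices on the left and $s=K-k$ on the right. For large $k$,
$$\frac{\theta M}{9\delta}\le s^2\le2kM.$$

Run Gaussianize with $A_1=A_2=\{1,\dots,d\}$. Proposition 4.1 applies with $P=k^3$. Put $v=\mathbf 1_{S_1}/\sqrt k$. Up to $o(1)$ in TV,
$$\frac{F+F^T}{\sqrt2}=\sqrt2\,\mu k\,vv^T+W.$$
Here $W$ is a GOE matrix: it is symmetric, and its independent centered Gaussian entries have variance one above the diagonal and variance two on it.

By (4.1), $2\mu^2\ge2c_2\theta H/\ell\ge1/\ell$, which means $\sqrt2\mu k\ge\beta\sqrt n$. We scale the matrix down and add an independent multiple of a GOE matrix, obtaining $Y=\beta\sqrt n\,vv^T+W$. Define
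$$\Omega=nI+\sqrt n\,Y=n\Sigma+\sqrt n\,W,\qquad \Sigma=I_d+\beta vv^T .$$

We claim that $\Omega$ is within $o(1)$ in TV of the Gram matrix $X^TX$ of $n$ samples from $\mathcal N(0,\Sigma)$. If $d^3/n\to0$, the Gram matrix of $n$ samples from $\mathcal N(0,I_d)$ is within $o(1)$ in TV of $nI+\sqrt nW$ [JL15, BDER16]. This applies because $d\le k^C$ and $n\ge k^{4C}$. Conjugating by $\Sigma^{1/2}$ shows that $X^TX$ is within $o(1)$ of
$$n\Sigma+\sqrt n\,\Sigma^{1/2}W\Sigma^{1/2}.$$

Now work in an orthonormal basis that starts with $v$. The laws of $\Sigma^{1/2}W\Sigma^{1/2}$ and $W$ differ only in the variances of $d$ independent entries, each by a factor $1+O(\beta)$. Their KL divergence is $O(d\beta^2)=O(dk^2/n)=o(1)$. This proves the claim.

The law of $X$ is invariant under left rotations. Given $X^TX=\Omega$, it is therefore the law of $Q\Omega^{1/2}$, where $Q$ is a uniformly random $n\times d$ matrix with orthonormal columns. We sample this matrix, and abandon the guess if $\Omega$ is not positive definite.

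Since $d\le p$, we can call the algorithm and run Cleanup exactly as in Section 7. Again $\eta k\gg\log M$ and $\delta s\gg\log N$. With probability $\pi-o(1)$, the union of the two returned sets is the planted independent set.

The running time is $n^{O(1)}T$, and $n\le N^{O(1)}$. If $T\le n^{c'\ell}$ for a small enough $c'$, this is eventually at most $N^{c/\delta}$. Hypothesis G then gives $\pi=o(1)$. ∎

## 9 Proof of Theorem 4.6

Let $M=N^{DC_0}$, and take $\theta$ and $c$ from Hypothesis B. Put $\delta=H/\ell$, with a constant $H\ge1$ to be chosen. Run Gaussianize on $\mathrm{BPIS}(N,M,\delta,\theta)$, with every $A_i$ equal to the whole left side. Proposition 4.1 applies with $P=N^D$.

Up to $o(1)$ in TV, the output is $\lambda_*u^{\otimes D}+G$, where $u=\mathbf 1_S/\sqrt K$. By (4.1),
$$\lambda_*^2=\mu^2K^D\ge c_D\theta\,\delta^{D-1}\Big(\frac{\theta N}{4\delta}\Big)^{D/2}=c_D\theta\Big(\frac\theta4\Big)^{D/2}H^{D/2-1}\lambda^2 .$$
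Choose $H$ so that $\lambda_*\ge\lambda$. Scale the array and add Gaussian noise to reduce the signal strength to $\lambda$. Then apply one uniformly random orthogonal matrix to all $D$ modes. The result is within $o(1)$ in TV of an instance of tensor PCA.

Rotate the algorithm's estimate back, and run Cleanup on it and on its negative, with $k=K$. We have $\eta K=\Omega(N^{\varepsilon/2})$, so Proposition 4.2 recovers the planted sets whenever the estimate is good, except with probability $o(1)$. The overhead is polynomial in $N$. Hypothesis B gives the theorem with $c'=c/(2H)$. ∎

## 10 Discussion

The reductions show that the enumeration of seeds in [HSV20, DKWB24, Nov23] cannot be substantially shortened unless the same is possible for planted independent sets. They preserve $1/\delta\asymp\ell$, so weaker hypotheses transfer as well. For example, hardness $\exp(\delta^{-1+o(1)})$ for the graph problem gives hardness $\exp(\ell^{1-o(1)})$ whenever $\ell=n^{\Omega(1)}$.

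The lower bounds are conditional, and we do not derive the hypotheses from the usual planted clique conjecture. Two further limitations remain.

First, constant $\beta$ requires Hypothesis B, for which we know no counterpart of the low-degree theorem in [SW25]. Hypothesis G reaches only polynomially small $\beta$. A heuristic count suggests why: a graph on $N$ vertices holds about $\delta N^2\log(1/\delta)$ random bits, too few to supply the noise of an $N\times N$ Gaussian matrix.

Second, $\beta$ must lie a constant factor below the spectral threshold $\sqrt{p/n}$. Reaching that threshold would require a sharp version of the hypothesis and a reduction with no constant loss.
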